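\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\co}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\VV}{\mathcal V}
\newcommand{\CH}{\widehat{\mathrm{CH}}{}}
\newcommand{\hC}{\widehat C}
\newcommand{\eu}{\widehat{\mathrm{eu}}}
\newcommand{\am}{\mathrm a}
\newcommand{\bs}{\mathbf s}
\newcommand{\gr}{\mathfrak g}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\curv}{curv}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
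\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

\begin{document}
\title[Pullbacks and products of arithmetic cycles]{Pullback and product formulas for arithmetic cycles on orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Special cycles on an orthogonal Shimura variety, with the Green currents of Garcia and Sankaran, define classes in arithmetic Chow groups. We compute the pullback of such a class to a smaller orthogonal Shimura variety, and the product of two such classes. The formulas hold for compact and noncompact Shimura varieties with any number of indefinite real places. Over $\Q$ they hold on the integral model over $\Z$ attached to an arbitrary lattice. Improper intersections are handled by a moving lemma that stays within the class of special cycles.
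\end{abstract}

\maketitle

\section{Introduction}

Kudla \cite{Ku04} predicts that the special cycles on an orthogonal Shimura variety, lifted to arithmetic Chow groups, are the Fourier coefficients of an arithmetic theta series. A theta series factors when the quadratic space is written as an orthogonal sum, and it factors when restricted to block diagonal matrices. For cycles, these two rules predict a pullback formula and a product formula.

The Green currents needed to state the formulas were constructed by Garcia--Sankaran \cite{GS}. Howard \cite{Ho} proved the pullback formula on the canonical model, for anisotropic quadratic spaces that are indefinite at one real place. He asked for extensions to noncompact Shimura varieties, to integral models, and to several indefinite places, and also for a product formula. We give all four.

The difficulty is that the intersections involved are improper. Howard treats them by computing Hu's specialization \cite{Hu} of the Green currents to the normal bundle. We move the cycles instead. A tuple of vectors $x$ is replaced by $x+e$, where $e$ is a linearly independent tuple in an auxiliary positive definite space. This produces a special cycle on a larger Shimura variety, and a congruence condition ensures that it restricts to exactly the cycle we began with. Near the original Shimura variety the moved cycles meet transversally in the generic fiber, and there both formulas are easy.

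\subsection{Statement of the main results}

Let $(V,Q)$ be a quadratic space of dimension $n+2\ge3$ over a totally real field $F$. Suppose it has signature $(n,2)$ at a set $\Theta$ of $q\ge1$ real places and is positive definite at the others. Put $G=\mathrm{Res}_{F/\Q}\mathrm{SO}(V)$. Any compact open $K\subset G(\A_f)$ determines a Shimura variety $M$ over the reflex field. If $K$ is not neat we regard $M$ as a stack.

By a class in $\CH^*(X)$ we mean a compatible family of Gillet--Soul\'e classes on all regular flat quasi-projective schemes mapping to $X$; see \S\ref{ss:stacks}. When $X$ is itself such a scheme, this is the usual arithmetic Chow ring.

Let $d\ge1$ and $T\in\Sym_d(F)$. Let $v=(v_\sigma)_{\sigma\in\Theta}$ be a tuple of positive definite real $d\times d$ matrices, and let $\varphi$ be a $K$-invariant $\Z$-valued Schwartz function on $\widehat V^d$. In \S\ref{ss:classes} we define
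\[
\hC_M(T,v,\varphi)\in\CH^{qd}(M).
\]
For nonsingular $T$ this is Kudla's cycle with its Garcia--Sankaran current. In the setting of \cite{Ho} it is the class defined there, for every $T$.

Now let $V=V_0\oplus W$ be an orthogonal decomposition with $W$ totally positive definite and $\dim V_0\ge3$. Any level $K_0\subset K$ for $V_0$ gives a finite morphism $i:M_0\to M$. For $y\in W^d$ write $T(y)$ for the moment matrix, and put $\varphi_y(x_0)=\varphi(x_0+y)$.

\begin{bigtheorem}\label{thmA}
The following identities hold in arithmetic Chow groups with integer coefficients:
\begin{align}
i^*\hC_M(T,v,\varphi)&=\sum_{y\in W^d}\hC_{M_0}(T-T(y),v,\varphi_y),\label{pull}\\
\hC_M(T_1,v_1,\varphi_1)\cdot\hC_M(T_2,v_2,\varphi_2)&=\sum_{T=\left(\begin{smallmatrix}T_1&*\\ *&T_2\end{smallmatrix}\right)}\hC_M(T,v_1\oplus v_2,\varphi_1\otimes\varphi_2).\label{prod}
\end{align}
No condition is placed on the Witt index of $V$, on the levels, or on the sizes and ranks of the matrices.
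\end{bigtheorem}

In each sum, all but finitely many terms have the form $(0,\eta)$ for an explicit smooth form $\eta$. These forms are summed in the $C^\infty$ topology. The formulas for $\mathrm{GSpin}(V)$ follow by pullback along the \'etale map to $M$. Taking $q=1$, $V$ anisotropic and $\varphi=\varphi_0\otimes\psi$ in \eqref{pull} gives Theorem A of \cite{Ho}.

For integral models take $F=\Q$, and let $L\subset V$ be any lattice with $Q(L)\subset\Z$. The GSpin Shimura variety of $L$ has a normal flat model $\MM(L)$ over $\Z$; see \S\ref{ss:lattices}. Away from the primes at which $L$ is not maximal, it is the model of \cite{HMP}. We now take $\varphi$ to be a $\Z$-valued function on $(L^\vee/L)^d$.

\begin{bigtheorem}\label{thmB}
There is a unique family of classes
\[
\hC_{\MM(L)}(T,v,\varphi)\in\CH^d(\MM(L))
\]
with rational coefficients, defined for all $L,d,T,v,\varphi$ and linear in $\varphi$, with the following properties.
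\begin{enumerate}
\item If $T$ is not positive semi-definite, the class is $(0,\gr)$, where $\gr$ is the Garcia--Sankaran form.
\item If $T$ is positive definite and $[L^\vee:L]$ is squarefree, the class is the corrected cycle of Howard--Madapusi \cite{HM} with the Garcia--Sankaran current.
\item The pullback formula \eqref{pull} holds for $\MM(L\cap V_0)\to\MM(L)$.
\end{enumerate}
These classes satisfy the product formula \eqref{prod}. After inverting the primes $p$ with $p^2\mid[L^\vee:L]$, they are given for all $T$ by the explicit formula of Definition \ref{def:classes}.
\end{bigtheorem}

\begin{remark}
Without Green currents, both formulas are in \cite{YZZ,Ku21} for canonical models and in \cite{HM} for regular integral models. With Green currents, the case of properly intersecting cycles in \eqref{prod} goes back to the star product formula of \cite{GS}, and a variant is used in \cite{Sa}. Improper intersections of arithmetic divisors are studied in \cite{KRY,AGHMP,HMP}. Enlarging $V$ by a positive definite space is the embedding trick of \cite{YZZ,HM}, where it serves to prove modularity.
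\end{remark}

\begin{remark}
We impose no growth conditions at the boundary, and prove nothing about toroidal compactifications. Integral models are treated only for $F=\Q$.
\end{remark}

\subsection{Outline of the paper}

In \S\ref{s:chow} we show that a Green current is determined by its restriction to the complement of its cycle, and we set up arithmetic Chow groups of stacks. In \S\ref{s:green} we treat transversal intersections and one simple self-intersection, on an arbitrary arithmetic variety. The moving lemma is in \S\ref{s:ortho}, where we prove Theorem \ref{thmA} together with its analogue for regular integral models. In \S\ref{s:lattices} we remove the regularity assumption and prove Theorem \ref{thmB}.

\section{Arithmetic intersection theory}\label{s:chow}

\subsection{Arithmetic Chow groups}

We work over one of two bases:
\begin{itemize}
\item[(A)] a number field contained in $\R$, made into an arithmetic ring by this one embedding;
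\item[(B)] the ring $\Z[\Sigma^{-1}]$, for a finite and possibly empty set of primes $\Sigma$.
\end{itemize}
An \emph{arithmetic variety} is a regular scheme, flat and quasi-projective over the base. Chow groups have integer coefficients in case (A) and are tensored with $\Q$ in case (B). Forms, currents and metrics are compatible with complex conjugation in the usual way. Write $\equiv$ for congruence modulo $\mathrm{Im}\,\partial+\mathrm{Im}\,\bar\partial$, and put
\[
\am(\eta)=(0,\eta),\qquad\curv(z,\gr)=dd^c\gr+\delta_z.
\]
Then $\am(\eta)\cdot\alpha=\am(\eta\wedge\curv\alpha)$. We use the following facts from \cite{GSo}.

\begin{itemize}
\item[(G1)] On a complex manifold, a current whose $dd^c$ is smooth is congruent to a smooth form. A smooth form congruent to $0$ as a current is $\partial u+\bar\partial u'$ with $u,u'$ smooth \cite[\S1.2]{GSo}.

\item[(G2)] Let $Z\subset X$ be closed, with generic fiber of codimension at least $r$. A class $z\in\mathrm{CH}^r_Z(X)$ determines a cycle on $X(\C)$, and a Green current $\gr$ for this cycle determines $(z,\gr)\in\CH^r(X)$. Suppose the preimage of a support, or the intersection of two supports, has the expected codimension in the generic fiber. Then the pullback or product is computed from the pullback or product with supports, and from the pullback or star product of Green forms of logarithmic type \cite[\S\S4.2, 4.4]{GSo}.

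\item[(G3)] Let $\alpha\in\CH^r(X\times\PP^1)$, and let $f$ be a rational function on $\PP^1$ with divisor $[t_1]-[t_2]$. If the fiber integral $\int_{\PP^1}\log|f|^2\curv\alpha$ vanishes, then $\alpha|_{t_1}=\alpha|_{t_2}$ \cite[\S4.4.6]{GSo}.
\end{itemize}

\subsection{Purity}

The next lemma is an analytic form of the purity on which Burgos \cite{Bu} bases his treatment of Green forms.

\begin{lemma}\label{lem:purity}
Let $Z$ be a closed analytic subset of codimension $c\ge r$ in a complex manifold $X$.
\begin{enumerate}
\item A $dd^c$-closed $(r-1,r-1)$-current that is congruent to $0$ on $X\smallsetminus Z$ is congruent to $0$ on $X$.
\item Suppose $c>r$. A smooth $(r-1,r-1)$-form on $X\smallsetminus Z$ whose $dd^c$ extends smoothly to $X$ is congruent to the restriction of a smooth form on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Bott--Chern complex $\mathcal B$ of weight $(r,r)$ sits in a triangle
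\[
\C[-1]\to\mathcal B\to\Omega^{\ge r}\oplus\overline\Omega{}^{\ge r}.
\]
It is quasi-isomorphic to a complex of fine sheaves whose differential from degree $2r-1$ to degree $2r$ is $\partial\bar\partial$ on $(r-1,r-1)$-forms, and whose preceding differential has image $\mathrm{Im}\,\partial+\mathrm{Im}\,\bar\partial$; see \cite{Sc}. We have $H^k_Z(X,\C)=0$ for $k<2c$, and $H^k_Z(X,\Omega^p)=0$ for $k<c$ by \cite{Sch}. Hence $H^k_Z(X,\mathcal B)=0$ for $k<r+c$. In view of (G1), the cases $k=2r-1$ and $k=2r$ give (1) and (2).
\end{proof}

\begin{corollary}\label{cor:purity}
Let $X$ be an arithmetic variety and $Z\subset X$ a closed subset whose generic fiber has codimension at least $r$.
\begin{enumerate}
\item Two Green currents for $z\in\mathrm{CH}^r_Z(X)$ that are congruent off $Z$ are congruent.
\item Let $f:X'\to X$ be such that $f^{-1}Z$ has generic fiber of codimension at least $r$. Let $\gr$ and $\gr'$ be Green currents for $z$ and $f^*z$. If $\gr$ is smooth off $Z$ and $\gr'=f^*\gr$ off $f^{-1}Z$, then $f^*(z,\gr)=(f^*z,\gr')$.
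\item If $Z$ has codimension greater than $r$ in $X$, then $\CH^r(X)\to\CH^r(X\smallsetminus Z)$ is injective. Its image contains every class whose curvature extends smoothly to $X(\C)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1) the two curvatures agree on a dense set, so the difference of the currents is $dd^c$-closed and Lemma \ref{lem:purity}(1) applies.

For (2), choose a Green form of logarithmic type congruent to $\gr$. Off $Z$ it differs from $\gr$ by $\partial u+\bar\partial u'$ with $u,u'$ smooth. Its pullback is therefore congruent to $\gr'$ off $f^{-1}Z$, and we apply (1).

For (3), note that $X$ and $X\smallsetminus Z$ have the same cycles and rational equivalences in codimension $r$. Injectivity then follows from (1). Given a class $(z,\gr)$ on $X\smallsetminus Z$ whose curvature extends, choose a Green current for the closure of $z$ and apply Lemma \ref{lem:purity}(2) to its difference with $\gr$.
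\end{proof}

\subsection{Stacks}\label{ss:stacks}

For a flat Deligne--Mumford stack $X$ over the base, put
\[
\CH^*(X)=\varprojlim_{U\to X}\CH^*(U),
\]
the limit being over all arithmetic varieties mapping to $X$. This is a ring, contravariant for all morphisms.

Suppose $X$ is regular. Following the method of \cite{EG}, an \emph{$r$-chart} of $X$ is an open substack $\VV^\circ$ of a vector bundle $\VV\to X$ such that $\VV^\circ$ is an arithmetic variety and its complement has codimension greater than $r$ in every fiber. Charts pull back to charts along open immersions and along finite morphisms from regular flat stacks.

\begin{lemma}\label{lem:stacks}
If $\VV^\circ$ is an $r$-chart, then $\CH^r(X)\to\CH^r(\VV^\circ)$ is injective. Suppose we are given classes $\alpha_U\in\CH^r(U)$ for the arithmetic varieties $U$ smooth over $X$, compatible with smooth pullback, whose curvatures come from one form on $X(\C)$. Then they are the values of a unique class in $\CH^r(X)$.
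\end{lemma}

\begin{proof}
Let $U\to X$ be any arithmetic variety. The maps
\[
\CH^r(U)\to\CH^r(U\times_X\VV)\to\CH^r(U\times_X\VV^\circ)
\]
are injective, the first because of the zero section and the second by Corollary \ref{cor:purity}(3). This proves the first claim.

By the same corollary, the pullback of $\alpha_{\VV^\circ}$ to $U\times_X\VV^\circ$ extends uniquely to $U\times_X\VV$. Restrict this extension to the zero section. Uniqueness shows that the resulting classes are compatible with all morphisms, and equal $\alpha_U$ when $U$ is smooth over $X$.
\end{proof}

The results of the next section are stated for arithmetic varieties. By Lemma \ref{lem:stacks} they also hold for regular stacks having charts, and for finite morphisms between them.

\section{Green currents of Garcia--Sankaran}\label{s:green}

\subsection{Construction of Green forms}

Let $\bar E=(E,h)$ be a hermitian holomorphic bundle of rank $r$ on a complex manifold, and let $s$ be a holomorphic section. In \cite[\S2.1]{GS}, following Quillen, Bismut and Bismut--Gillet--Soul\'e (see \cite{BGS}), forms $\varphi^\circ(s)$ and $\nu^\circ(s)$ are attached to the Koszul complex of $s$. Put
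\[
\omega(s)=(-2\pi i)^{-r}\varphi^\circ(s)_{[2r]},\qquad\nu(s)=(-2\pi i)^{1-r}\nu^\circ(s)_{[2r-2]}.
\]
These forms are functorial in $(\bar E,s)$, and $\omega(0)=c_r(\bar E)$. Each is $e^{-2\pi h(s)}$ times a polynomial in $\nabla s$, its adjoint, and the curvature. They satisfy
\begin{equation}\label{transgression}
dd^c\nu(\sqrt t\,s)=-t\,\partial_t\,\omega(\sqrt t\,s).
\end{equation}
For an orthogonal direct sum,
\begin{equation}\label{mult}
\begin{aligned}
\omega(s_1,s_2)&=\omega(s_1)\wedge\omega(s_2),\\
\nu(s_1,s_2)&=\nu(s_1)\wedge\omega(s_2)+\omega(s_1)\wedge\nu(s_2).
\end{aligned}
\end{equation}
Indeed, the same identities hold for $\varphi^\circ$ and $\nu^\circ$. These have no components in degrees below $2r$ and $2r-2$, because the supertrace on $\wedge E^\vee$ vanishes on elements of Clifford degree less than $2r$.

Off the zeros of $s$ define
\[
\gr(s)=\int_1^\infty\nu(\sqrt t\,s)\,\frac{dt}t.
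\]
If $s$ is transversal to the zero section, this is a Green form for its zero locus, with curvature $\omega(s)$ \cite[\S2.1]{GS}. If $r=1$ then
\begin{equation}\label{rankone}
\gr(s)=-\log(2\pi e^\gamma h(s))+h(s)\cdot(\text{smooth function}),
\end{equation}
where $\gamma$ is Euler's constant.

\begin{definition}
A \emph{multisection} $\bs$ of $\bar E$ consists of a covering space $Y\to X$, a locally constant weight $m:Y\to\Z$, and a holomorphic section of $E$ over $Y$. Sheets of weight $0$ are ignored. We require that each point of $X$ have an evenly covered neighborhood on which the sections $s_\alpha$ given by the sheets satisfy
\[
\sum_\alpha|m_\alpha|\,\big(1+\sup h(s_\alpha)\big)^k\exp\big(-\epsilon\inf h(s_\alpha)\big)<\infty
\]
for all $k,\epsilon>0$.
\end{definition}

The condition is independent of the metric. Multisections can be pulled back, and added by disjoint union. The fiber product of coverings gives a multisection $\bs_1\times\bs_2$ of the orthogonal sum, the weights being multiplied.

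Locally only finitely many $s_\alpha$ have zeros, so the union $|\bs|$ of their zero loci is closed and analytic. By Cauchy's estimates, the weighted sums $\omega(\bs)$ and $\nu(\bs)$ converge in the $C^\infty$ topology. So does $\gr(\bs)$, off $|\bs|$. For $t\ge1$ the forms $\omega(\sqrt t\,\bs)$ and $\nu(\sqrt t\,\bs)$ and their derivatives have locally polynomial growth in $t$, and they decay exponentially off $|\bs|$.

Call $\bs$ \emph{transversal} if every $s_\alpha$ is. Then $\gr(\bs)$ is a Green form for the weighted sum of the zero loci, with curvature $\omega(\bs)$. A \emph{transversal cycle} on an arithmetic variety $X$ is a pair $(z,\bs)$ in which $\bs$ is transversal, $z\in\mathrm{CH}^r_Z(X)$ for a closed set $Z$ with $Z(\C)=|\bs|$, and the complex cycle of $z$ is this weighted sum. It has a class $(z,\gr(\bs))\in\CH^r(X)$.

\subsection{The star product formula}

Part (2) of the following proposition is essentially the star product formula of \cite{GS}. We include a proof in the generality we need.

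\begin{proposition}\label{prop:transversal}
Let $(z,\bs)$, $(z_1,\bs_1)$ and $(z_2,\bs_2)$ be transversal cycles.
\begin{enumerate}
\item If $f^*\bs$ is transversal, then $f^*(z,\gr(\bs))=(f^*z,\gr(f^*\bs))$.
\item If $\bs_1\times\bs_2$ is transversal, then
\[
(z_1,\gr(\bs_1))\cdot(z_2,\gr(\bs_2))=(z_1z_2,\gr(\bs_1\times\bs_2)).
\]
\item For arbitrary multisections $\bs_1,\bs_2$ with $|\bs_1|=\emptyset$, we have
\[
\gr(\bs_1)\wedge\omega(\bs_2)\equiv\gr(\bs_1\times\bs_2).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Corollary \ref{cor:purity}(2). By Corollary \ref{cor:purity}(1), we may prove the other two on the complement $X^\circ$ of $|\bs_1|\cap|\bs_2|$.

Let $\omega_k,\nu_k,\gr_k$ be attached to $\sqrt t\,\bs_k$, and let $\delta_1$ be integration over the cycle of $\bs_1$. On $X^\circ$ put
\[
\sigma_t=\gr_2\wedge\delta_1+\gr_1\wedge\omega_2,
\]
omitting the first term in case (3). In case (2), $\sigma_1$ represents the star product on $X^\circ$. Indeed, replacing $\gr_2$ by a congruent form of logarithmic type changes it off $|\bs_2|$ by $\partial u+\bar\partial u'$ with $u,u'$ smooth, and the currents $u\wedge\delta_1$ and $u'\wedge\delta_1$ extend by zero to $X^\circ$.

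Using $t\partial_t\gr_k=-\nu_k$, the equation $dd^c\gr_1=\omega_1-\delta_1$, and \eqref{transgression}, we find
\[
-t\partial_t\sigma_t=\nu_1\wedge\omega_2+\omega_1\wedge\nu_2+\frac i{2\pi}\Big(\partial(\gr_1\wedge\bar\partial\nu_2)+\bar\partial(\partial\gr_1\wedge\nu_2)\Big).
\]
Near each point of $X^\circ$ one of the $\bs_k$ has no zeros. Its forms decay exponentially with all derivatives, while the forms and currents of the other grow at most polynomially. Thus $\sigma_t\to0$, and we may integrate every term against $dt/t$ over $[1,\infty)$. By \eqref{mult} the result is $\sigma_1\equiv\gr(\bs_1\times\bs_2)$.
\end{proof}

\subsection{The Euler class}

Let $\bar E$ be a hermitian vector bundle of rank $r$ on an arithmetic variety $X$. The tautological section on the total space of $E$ is transversal, and so defines a class there. Let
\[
\eu(\bar E)\in\CH^r(X)
\]
be its pullback by the zero section. Its curvature is $c_r(\bar E)$. By Proposition \ref{prop:transversal} it is functorial, and multiplicative in orthogonal direct sums. For a line bundle, \eqref{rankone} gives
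\begin{equation}\label{eulerline}
\eu(\bar E)=\widehat c_1(\bar E)-\am(\log(2\pi e^\gamma)).
\end{equation}

\begin{lemma}\label{lem:shear}
Let $(z,\bs)$ be a transversal cycle for $E$ on $X$, and let $E'\subset E$ be a holomorphic subbundle. Let $h_+$ and $h_-$ be metrics on $E$ that induce the same metrics on $E'$ and on $E/E'$, and for each of which the orthogonal complement of $E'$ is holomorphic. Suppose $j:X'\to X$ satisfies $j^*\bs=\bs^++\bs^-$, where $\bs^+$ takes values in $E'$ and $\bs^-$ has no zeros. Then
\[
j^*(z,\gr(\bs))-\am(\gr(\bs^-))
\]
is the same for $h_+$ and for $h_-$.
\end{lemma}

\begin{proof}
Write the two orthogonal splittings $E/E'\to E$ as $\lambda\pm b$, with $b:E/E'\to E'$. For $t\in\PP^1(\C)$, let $h_t$ be the metric that induces the given metrics on $E'$ and $E/E'$ and whose orthogonal splitting is
\[
\lambda+\frac{2\,\mathrm{Re}(t)}{1+|t|^2}\,b.
\]
These define a smooth metric over $X\times\PP^1$. Forming the displayed class with it gives $\alpha\in\CH^r(X'\times\PP^1)$, with curvature $\omega(\bs^+)$. By Proposition \ref{prop:transversal}(1), the classes to be compared are the restrictions of $\alpha$ to $t=\pm1$.

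The holomorphic involution of $E$ that is $1$ on $E'$ and $-1$ on the image of $\lambda$ fixes $\bs^+$ and carries $h_t$ to $h_{-t}$. Hence $\curv\alpha$ is invariant under $t\mapsto-t$. The function $\log|(t-1)/(t+1)|^2$ is odd, so (G3) applies.
\end{proof}

Apply the lemma to the tautological section. It shows that if $E=E'\oplus E''$ algebraically and the orthogonal complement of $E'$ is holomorphic, then
\begin{equation}\label{whitney}
\eu(\bar E)=\eu(\bar E')\cdot\eu(\bar E''),
\end{equation}
where $E''$ carries the quotient metric.

The only improper intersection that we compute directly is the following self-intersection.

\begin{lemma}\label{lem:self}
Let $(z,\bs)$ be a transversal cycle for a hermitian vector bundle $\bar E$ on $X$. Suppose $j:X'\to X$ is such that $j^*\bs$ is the sum of one sheet of weight $1$, carrying the zero section, and a multisection $\bs^-$ without zeros. Let $s$ denote the section on the distinguished sheet. Assume one of the following.
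\begin{enumerate}
\item We are in case (A), and $ds:j^*T_X\to j^*E$ is algebraic over the base.
\item The rank is $1$, $z$ is a Cartier divisor, and the isomorphism $j^*\co(z)\cong j^*E$ on $X'(\C)$ induced by $1\mapsto s$ comes from an isomorphism on $X'$.
\end{enumerate}
Then $j^*(z,\gr(\bs))=\eu(j^*\bar E)+\am(\gr(\bs^-))$.
\end{lemma}

\begin{proof}
Near the image of $j$, the difference $\gr(\bs)-\gr(s)$ is smooth and pulls back to $\gr(\bs^-)$. Under (2), the class $(z,\gr(\bs))$ is $\widehat c_1$ of $\co(z)$ with the metric $-\log\|1\|^2=\gr(\bs)$. The claim then follows from \eqref{rankone} and \eqref{eulerline}.

Assume (1). The support $Z$ is smooth along $j(X')$. After shrinking $X$ we may assume that $Z$ is smooth and that all its components meet $j(X')$. Exactly one sheet then vanishes over each point of $Z(\C)$, and it has weight $1$. So $z=Z$, and $s$ is defined on a neighborhood of $Z(\C)$. Give the normal bundle $N$ of $Z$ the metric induced by $ds$. Choose a cutoff function $\chi$ supported in this neighborhood and equal to $1$ near $Z(\C)$. It suffices to show that
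\[
\Delta(X,Z,s)=(Z,\chi\gr(s))|_Z-\eu(\bar N)
\]
vanishes. This class is independent of $\chi$, and its curvature is zero because $\omega(0)=c_r(\bar E)$.

Let $D\to\PP^1$ be the deformation to the normal bundle, with fiber $N$ over $0$ and fiber $X$ elsewhere. Let $\tau$ be the coordinate section of $\co(1)$ vanishing at $0$. Near $Z\times\PP^1\subset D$, the quotient $s/\tau$ is a holomorphic section of $E\otimes\co(-1)$, where $\co(1)$ has the Fubini--Study metric. It cuts out $Z\times\PP^1$, transversally in every fiber. On the fiber over $0$ it is the tautological section.

By Corollary \ref{cor:purity}(2), the class $\Delta(D,Z\times\PP^1,s/\tau)$ restricts to $\Delta(X,Z,s)$ at $\infty$. At $0$ it restricts to the corresponding class for the tautological section, which is zero by the definition of $\eu$. Its curvature vanishes, so (G3) finishes the proof.
\end{proof}

\section{Orthogonal Shimura varieties}\label{s:ortho}

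\subsection{The Shimura variety}

We treat two cases together. In case (A), $M$ is the canonical model of the introduction, $R=F$, and $L$ is any $K$-stable lattice in $V$.

In case (B) we take $F=\Q$, $R=\Z$ and $G=\mathrm{GSpin}(V)$. The lattice $L$ is \emph{regular}, by which we mean that $Q(L)\subset\Z$ and $p^2\nmid[L^\vee:L]$ for $p\notin\Sigma$. The group $K$ is the kernel of the action on $L^\vee/L$, and Schwartz functions are functions on $(L^\vee/L)^d$. Here $M$ denotes the integral model over $\Z[\Sigma^{-1}]$ of \cite[\S6]{HMP}, which is regular by \cite[\S2.2]{HM}. In pullback statements we take $L_0=L\cap V_0$ and assume it is regular too. The morphism $i:M_0\to M$ is then finite.

Write $[x,y]=Q(x+y)-Q(x)-Q(y)$ and $T(x)=\frac12([x_k,x_l])$. In both cases
\[
M(\C)=G(\Q)\backslash\DD\times G(\A_f)/K,\qquad\DD=\prod_{\sigma\in\Theta}\DD_\sigma,
\]
where $\DD_\sigma$ is the space of isotropic lines $\C z\subset V\otimes_\sigma\C$ with $[z,\bar z]<0$. Metrize these lines by $-[z,\bar z]/2$, and let $\EE$ be the direct sum over $\Theta$ of their duals. Pairing with $x\in V$ defines a holomorphic section $s(x)$ of $\EE$ on $\DD$.

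The bundle $\EE$ descends to $M$, compatibly with $i$ and with the action of $R$. In case (A) this follows from the theory of automorphic vector bundles \cite{Mi}: it is a quotient of the flat bundle attached to $V$. In case (B) it is the inverse of the tautological line bundle of \cite[\S6]{HMP}. Let $\bar\EE_v$ be $\EE^{\oplus d}$ with the metric
\[
h_v(s)=\sum_{\sigma\in\Theta}\sum_{k,l}v_{\sigma,kl}\,h(s_{k,\sigma},s_{l,\sigma}).
\]

The stack $M$ has $r$-charts for all $r$. In case (A) it is the quotient of a quasi-projective variety by a finite group, and we let $\mathcal F$ be the bundle given by the regular representation. In case (B) the Kuga--Satake construction makes $M$ finite over a moduli stack of polarized abelian varieties, whose coarse space is quasi-projective. We let $\mathcal F$ be the bundle of functions on the $12$-torsion of the abelian scheme. In each case automorphism groups act faithfully on the fibers of $\mathcal F$; in case (B) this is Serre's rigidity lemma. The locus without automorphisms in $\mathcal F^{\oplus(r+1)}$ is then an $r$-chart.

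\subsection{Special cycles}

We call a symbol $\xi=[T,v,\varphi]$ a \emph{term}. It is \emph{negative} if $T$ is not totally positive semi-definite. Its multisection $\bs(\xi)$ of $\bar\EE_v$ is given by the covering
\[
G(\Q)\backslash\big(\DD\times G(\A_f)/K\times\{x\in V^d:T(x)=T\}\big)\to M(\C),
\]
with weight $\varphi(g^{-1}x)$ and section $s(x)$ at $(z,g,x)$. To check convergence, note that $Q(x)+h(s(x)_\sigma)$ is a positive definite form on $V\otimes_\sigma\R$ for $\sigma\in\Theta$. Hence, for $T(x)=T$,
\[
c|x|^2-C\le h_v(s(x))\le C|x|^2
\]
locally uniformly on $\DD$, where $|\cdot|$ is a norm on $V^d\otimes_\Q\R$. Only $x$ in a lattice have nonzero weight. Complex conjugation acts by $z\mapsto\bar z$ and preserves all these data.

The section $s(x)$ has zeros if and only if the span of $x$ is totally positive definite. It is transversal if $T$ is totally positive definite.

Define formal sums
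\begin{equation}\label{formal}
\begin{aligned}
i^*[T,v,\varphi]&=\sum_{y\in W^d}[T-T(y),v,\varphi_y],\\
[T_1,v_1,\varphi_1]\cdot[T_2,v_2,\varphi_2]&=\sum_{T=\left(\begin{smallmatrix}T_1&*\\ *&T_2\end{smallmatrix}\right)}[T,v_1\oplus v_2,\varphi_1\otimes\varphi_2].
\end{aligned}
\end{equation}
Since $s(x_0+y)=s(x_0)$ on $\DD_0$, we have
\[
\bs(i^*\xi)=i^*\bs(\xi),\qquad\bs(\xi_1\xi_2)=\bs(\xi_1)\times\bs(\xi_2).
\]
For $A\in\GL_d(R)$ put
\[
{}^AT={}^tA\,TA,\qquad{}^Av=A^{-1}v\,{}^tA^{-1},\qquad{}^A\varphi(x)=\varphi(xA^{-1}).
\]
The map $x\mapsto xA$ identifies $\bs(\xi)$ isometrically with $\bs({}^A\xi)$.

Each term has a closed \emph{support} $|\xi|\subset M$ with complex points $|\bs(\xi)|$. If $T$ is totally positive definite, it also has a class $z(\xi)\in\mathrm{CH}^{qd}_{|\xi|}(M)$, linear in $\varphi$, for which $(z(\xi),\bs(\xi))$ is a transversal cycle. In case (A) these are Kudla's cycles \cite{Ku97,Ku21}.

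In case (B) we recall the following from \cite[\S\S2, 5]{HM}. Each geometric point of $M$ has a positive definite space of special quasi-endomorphisms. It has disjoint subsets $V_\mu$ for $\mu\in L^\vee/L$, which are compatible with addition and satisfy $Q(x)\equiv Q(\mu)\bmod\Z$ for $x\in V_\mu$. Tuples $x\in\prod V_{\mu_k}$ with $T(x)=T$ are parametrized by a finite unramified morphism $\ZZ(T,\mu)\to M$. It is empty unless $T$ is positive semi-definite and
\begin{equation}\label{congruence}
2T_{kl}\equiv[\mu_k,\mu_l]\pmod\Z\quad\text{for all }k,l.
\end{equation}
Pullbacks and fiber products of these stacks decompose as in \eqref{formal}. The support $|\xi|$ is the union of their images over those $\mu$ with $\varphi(\mu)\ne0$.

For positive definite $T$, each $\ZZ(T_{kk},\mu_k)$ is \'etale locally a disjoint union of Cartier divisors, and $\ZZ(T,\mu)$ is open and closed in their fiber product. The corresponding summand of the derived tensor product of their structure sheaves defines the corrected class $\mathcal C(T,\mu)$, with support on $\ZZ(T,\mu)$. We put $z(\xi)=\sum_\mu\varphi(\mu)\,\mathcal C(T,\mu)$.

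A \emph{special sum} is a formal sum of terms with the same $v$, such that all but finitely many terms have empty support and the sum of the $\bs(\xi)$ is a multisection. Its support is the union of the supports of its terms. The operations \eqref{formal} preserve special sums. A special sum is \emph{transversal} on an open substack if every term with singular matrix has support disjoint from that substack. There we let $z(\xi)$ be the sum of the classes of the totally positive definite terms.

We need four facts.
\begin{itemize}
\item[(S1)] Negative terms have empty support, and $i^{-1}|\xi|=|i^*\xi|$ and $|\xi_1|\cap|\xi_2|=|\xi_1\xi_2|$. The terms $[\diag(S,0),v,\varphi]$ and $[S,v',\varphi(\cdot,0)]$ have the same support.

\item[(S2)] On open substacks where the sums on both sides are transversal, $i^*z(\xi)=z(i^*\xi)$ and $z(\xi_1)z(\xi_2)=z(\xi_1\xi_2)$ in Chow groups with supports.

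\item[(S3)] We have $|{}^A\xi|=|\xi|$. For totally positive definite $T$, we have $z({}^A\xi)=z(\xi)$ with supports.

\item[(S4)] Let $0\ne y\in W$. In case (A), the derivative $ds(y):i^*T_M\to\EE$ is algebraic over the reflex field. In case (B), if $y\in L^\vee$ then $i$ factors through $\ZZ(Q(y),y)$, and $ds(y)$ extends to an isomorphism over $M_0$ from the normal bundle of this divisor to $\EE$.
\end{itemize}

In case (A), facts (S1)--(S3) can be read off from the complex points. Fact (S4) holds because $ds(y)$ is the Kodaira--Spencer map evaluated on the flat section $y$; compare \cite[\S4.5]{Ho}.

In case (B), fact (S1) follows from the moduli description. Fact (S2) follows from the definition by derived tensor products, since along a positive definite term each of the divisors pulls back to a divisor. Fact (S3) is the linear invariance theorem of \cite[\S5]{HM}. The isomorphism in (S4) is given by the obstruction to deforming the special endomorphism $y$, which is the image in $\EE$ of the parallel transport of its de Rham realization; see \cite[\S\S6.5--6.6]{HMP}.

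\subsection{Arithmetic cycle classes}\label{ss:classes}

For a term $\xi=[T,v,\varphi]$ write $\bs(\xi)=\bs^+(\xi)+\bs^-(\xi)$, where $\bs^+$ consists of the sheets on which $x$ spans a totally positive definite space. The multisection $\bs^-$ has no zeros. For singular $T$ it includes the tuples whose span is degenerate, which occur when $V$ is isotropic.

\begin{definition}\label{def:classes}
If $\xi$ is negative, put $\hC^+(\xi)=0$. Otherwise choose $A\in\GL_d(R)$ with ${}^AT=\diag(S,0)$ and $S$ totally positive definite. Let $v'$ be the upper left block of ${}^Av$, of the same size as $S$, and let $v''$ be its Schur complement. Put $\zeta=[S,v',{}^A\varphi(\cdot,0)]$ and
\[
\hC^+(\xi)=\big(z(\zeta),\gr(\bs(\zeta))\big)\cdot\eu(\bar\EE_{v''}).
\]
When $T=0$ the first factor means $\varphi(0)$, and when $T$ is nonsingular the second means $1$. For every term, define
\[
\hC_M(T,v,\varphi)=\hC(\xi)=\hC^+(\xi)+\am\big(\gr(\bs^-(\xi))\big).
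\]
\end{definition}

If $|\xi|$ is empty then $\hC^+(\xi)=0$. The last formula therefore also defines $\hC(\xi)$ for special sums.

\begin{lemma}\label{lem:basic}
The class $\hC(\xi)$ is independent of $A$, linear in $\varphi$, and unchanged by $\xi\mapsto{}^A\xi$. For special sums the following hold.
\begin{enumerate}
\item The curvatures of $\hC^+(\xi)$ and $\hC(\xi)$ are $\omega(\bs^+(\xi))$ and $\omega(\bs(\xi))$.
\item Off $|\xi|$ we have $\hC(\xi)=\am(\gr(\bs(\xi)))$.
\item Where $\xi$ is transversal, $\hC(\xi)=(z(\xi),\gr(\bs(\xi)))$.
\item If $|\xi_1|$ or $|\xi_2|$ is empty, then $\hC(\xi_1)\hC(\xi_2)=\hC(\xi_1\xi_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrices $v'$ and $v''$ give the induced metrics on the subbundle of $\bar\EE_{{}^Av}$ formed by the first coordinates and on its quotient. Changing $A$ changes these two bundles by algebraic isometries. So (S3) gives independence of $A$, and invariance follows. Linearity is clear.

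The orthogonal complement of the subbundle is holomorphic. Hence $\bs^+(\xi)$ is isometric to the product of $\bs(\zeta)$ with the zero section of $\bar\EE_{v''}$. Now \eqref{mult} gives (1), and Proposition \ref{prop:transversal}(3) with (S1) gives (2). Part (3) follows from (2). Part (4) follows from (1), (2) and Proposition \ref{prop:transversal}(3).
\end{proof}

\begin{remark}
Suppose $q=1$, and let $k$ be the size of $v''$. By \eqref{eulerline} and \eqref{whitney},
\[
\eu(\bar\EE_{v''})=\big(\widehat c_1(\bar\EE)-\am(\log(2\pi e^\gamma))\big)^k-\am\big(\log\det(v'')\,c_1(\bar\EE)^{k-1}\big).
\]
If $V$ is anisotropic and $T$ is totally positive semi-definite, then $\bs^-$ is empty, and Definition \ref{def:classes} becomes the description of the classes given in \cite[\S4.3]{Ho}. For all other $T$, both definitions give $\am(\gr(\bs(\xi)))$.
\end{remark}

The following theorem contains Theorem \ref{thmA}.

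\begin{theorem}\label{thm:main}
In cases (A) and (B), all special sums satisfy
\[
i^*\hC(\xi)=\hC(i^*\xi),\qquad\hC(\xi_1)\hC(\xi_2)=\hC(\xi_1\xi_2).
\]
\end{theorem}

Put $\Delta_i(\xi)=i^*\hC(\xi)-\hC(i^*\xi)$. This is additive in $\xi$, linear in $\varphi$, and invariant under $\GL_d(R)$. For a composition of two such morphisms,
\begin{equation}\label{cocycle}
\Delta_{f\circ f'}(\xi)=f'^*\Delta_f(\xi)+\Delta_{f'}(f^*\xi).
\end{equation}

\begin{lemma}\label{lem:easy}
\begin{enumerate}
\item If $|\xi|$ does not meet $i(M_0)$, then $\Delta_i(\xi)=0$.
\item If $\xi$ is transversal on $M$, then $\Delta_i(\xi)$ vanishes on any open substack where $i^*\xi$ is transversal.
\item The product formula holds on any open substack where $\xi_1$, $\xi_2$ and $\xi_1\xi_2$ are transversal.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{lem:basic}(2) and (S1). The other two follow from Lemma \ref{lem:basic}(3), (S2) and Proposition \ref{prop:transversal}.
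\end{proof}

\subsection{The moving lemma}

Let $\Lambda$ be a lattice in a totally positive definite space $P$, and let $e\in P^d$ be linearly independent. In case (B) we require that $e\in(\Lambda^\vee)^d$ and that $L\oplus\Lambda$ be regular. The space $V\oplus P$ has a Shimura variety $M^\sharp$, with a morphism $j:M\to M^\sharp$.

In case (B) we define $M^\sharp$ using $L\oplus\Lambda$. In case (A) we use any level that contains $K$ and fixes the finitely many Schwartz functions occurring in the argument at hand. Such levels exist because $K$ acts trivially on $P$.

Let $\psi_e$ be the characteristic function of $e+\widehat\Lambda^d$, and put
\[
[T,v,\varphi]^\sharp=[T+T(e),v,\varphi\otimes\psi_e].
\]
Say that $e$ \emph{isolates} $T$ if, for each $k$, no $y\in e_k+\Lambda$ other than $e_k$ makes $T_{kk}+Q(e_k)-Q(y)$ totally nonnegative. This condition involves only the diagonal of $T$, and persists when the diagonal entries decrease. If it holds for the matrix of a term $\xi$, then
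\begin{equation}\label{isolate}
j^*\xi^\sharp=\xi+(\text{negative terms}).
\end{equation}
In that case there are two possibilities, and in both $\xi^\sharp$ is transversal near $j(M)$:
\begin{equation}\label{dichotomy}
\begin{aligned}
\xi\text{ not negative}&\implies T+T(e)\text{ is totally positive definite};\\
\xi\text{ negative}&\implies|\xi^\sharp|\cap j(M)=\emptyset.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:exist}
Given finitely many pairs $(T,A)$ with $A\in\GL_d(R)$, we can choose $(\Lambda,e)$ so that $eA$ isolates ${}^AT$ for each pair. In case (B) we can also make $L\oplus\Lambda$ regular for finitely many given regular lattices $L$.
\end{lemma}

\begin{proof}
By the triangle inequality for $\mathrm{Tr}_{F/\Q}Q$, it suffices to keep the $e_k$ bounded while making the minimum of $\Lambda$ arbitrarily large. In case (A) take $P=F^d$ with the sum of squares, $e$ the standard basis, and $\Lambda=N\co_F^d$ with $N$ large.

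In case (B) let $\Lambda$ be the orthogonal sum of $d$ binary lattices with forms
\[
NX^2+XY+c_kY^2,\qquad c_k\ge N.
\]
By Dirichlet's theorem we may take the discriminants $\ell_k=4Nc_k-1$ to be distinct primes not dividing any given $[L^\vee:L]$. The minimum of $\Lambda$ is $N$. The first vector $e_k$ of the dual basis of the $k$-th summand has $Q(e_k)=c_k/\ell_k<1$.
\end{proof}

\begin{lemma}\label{lem:movedproduct}
Let $\xi_1,\xi_2$ be terms with matrices $T_1,T_2$, neither of them negative. Suppose $e=(e',e'')$ isolates $\diag(T_1,T_2)$, and form $\xi_1^\sharp$ and $\xi_2^\sharp$ using $e'$ and $e''$. Then $\xi_1^\sharp\xi_2^\sharp=(\xi_1\xi_2)^\sharp$, and
\[
j^*\hC(\xi_1^\sharp)\cdot j^*\hC(\xi_2^\sharp)=j^*\hC(\xi_1^\sharp\xi_2^\sharp).
\]
\end{lemma}

\begin{proof}
The first claim is clear from \eqref{formal}. The tuple $e$ isolates every term of $\xi_1\xi_2$. By \eqref{dichotomy}, all three sums are transversal on an open neighborhood of $j(M)$. Apply Lemma \ref{lem:easy}(3).
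\end{proof}

The next proposition shows that the class of Definition \ref{def:classes} is the pullback of a transversal one, up to the explicit smooth forms coming from negative terms.

\begin{proposition}\label{prop:moving}
Let $\xi=[T,v,\varphi]$ be a term that is not negative, and choose $A$ as in Definition \ref{def:classes}. If $e$ isolates $T$ and $eA$ isolates ${}^AT$, then $\Delta_j(\xi^\sharp)=0$.
\end{proposition}

\begin{proof}
Write $1_L$ for the characteristic function of $\widehat L$, and put
\[
\varphi_*={}^A\varphi(\cdot,0)\otimes1_L\otimes\cdots\otimes1_L,\qquad\Phi={}^A\varphi\otimes{}^A\psi_e-\varphi_*\otimes\psi_{eA}.
\]
Consider the pullback of $[{}^AT+T(eA),{}^Av,\Phi]$ to $M$. By the two isolation hypotheses, its terms with $y\ne eA$ are negative or zero. Its term with $y=eA$ has empty support by (S1), as ${}^A\varphi-\varphi_*$ vanishes when the last coordinates are $0$. By Lemma \ref{lem:easy}(1), we may therefore assume that
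\[
T=\diag(S,0),\qquad\varphi=\varphi'\otimes1_L\otimes\cdots\otimes1_L,
\]
and that $e$ isolates $T$. We treat this case by induction on $d$.

If $T$ is nonsingular, then $j^*\xi^\sharp$ is transversal by \eqref{isolate}, and Lemma \ref{lem:easy}(2) applies.

If $d=1$ and $T=0$, we may assume $\varphi=1_L$. By \eqref{isolate}, the only sheet of $j^*\bs(\xi^\sharp)$ having zeros is the one given by $e$, and its section vanishes identically. In case (B), moreover,
\[
\ZZ^\sharp(Q(e),e)\times_{M^\sharp}M=\ZZ(0,0)=M.
\]
So $j^*\co(z(\xi^\sharp))$ is the pullback of the normal bundle of this divisor. In both cases (S4) supplies a hypothesis of Lemma \ref{lem:self}, whose conclusion is $\Delta_j(\xi^\sharp)=0$.

Finally suppose $d>1$ and $T=\diag(T_1,0)$, with $T_1$ of size $d-1$. Let $v_1$ be the corresponding block of $v$, and let $w$ be its Schur complement. We have
\[
\Delta_j(\xi^\sharp)=\Big(j^*\hC(\xi^\sharp)-\am\big(\gr(\bs^-(j^*\xi^\sharp))\big)\Big)-\hC^+(\xi).
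\]
The multisection $\bs^+(\xi)$ takes values in the first $d-1$ copies of $\EE$. By Lemma \ref{lem:shear}, the expression in parentheses is unchanged when $v$ is replaced by $v_1\oplus w$. By \eqref{whitney}, so is $\hC^+(\xi)$. We therefore assume $v=v_1\oplus w$.

Write $\varphi=\varphi_1\otimes1_L$, and put $\xi_1=[T_1,v_1,\varphi_1]$ and $\xi_2=[0,w,1_L]$. Then
\[
\xi_1\xi_2=\xi+(\text{negative terms}),\qquad\hC^+(\xi_1)\hC^+(\xi_2)=\hC^+(\xi),
\]
and $\bs^+(\xi_1)\times\bs^+(\xi_2)=\bs^+(\xi)$. Put $\eta_k=j^*\xi_k^\sharp$ and $\bs_k=\bs(\eta_k)$. Lemma \ref{lem:movedproduct}, the induction hypothesis and Proposition \ref{prop:transversal}(3) give
\begin{align*}
j^*\hC(\xi_1^\sharp\xi_2^\sharp)&=\hC(\eta_1)\hC(\eta_2)\\
&=\hC^+(\xi)+\am\big(\gr(\bs_1^-)\wedge\omega(\bs_2)+\omega(\bs_1^+)\wedge\gr(\bs_2^-)\big)\\
&=\hC^+(\xi)+\am\big(\gr(\bs_1^-\times\bs_2)+\gr(\bs_1^+\times\bs_2^-)\big)\\
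&=\hC(\eta_1\eta_2).
\end{align*}
Thus $\Delta_j((\xi_1\xi_2)^\sharp)=0$. The negative terms of $\xi_1\xi_2$ contribute nothing, by \eqref{dichotomy} and Lemma \ref{lem:easy}(1). Hence $\Delta_j(\xi^\sharp)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[The pullback formula]
By Lemma \ref{lem:easy}(1) we may assume that $\xi$ is a single term and is not negative. Only finitely many nonzero terms of $i^*\xi$ are not negative. Use Lemma \ref{lem:exist} to choose $(\Lambda,e)$ so that Proposition \ref{prop:moving} applies to each of them and to $\xi$. The diagonal entries of every term of $i^*\xi$ are at most those of $\xi$, so $e$ isolates all of these terms.

Adding $P$ to both $V_0$ and $V$ gives a commutative square
\[
\begin{array}{ccc}
M_0&\xrightarrow{\ i\ }&M\\
{\scriptstyle j_0}\downarrow&&\downarrow{\scriptstyle j}\\
M_0^\sharp&\xrightarrow{\ i^\sharp\ }&M^\sharp,
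\end{array}
\]
and $i^{\sharp*}\xi^\sharp=(i^*\xi)^\sharp$. Apply \eqref{cocycle} to the two paths from $M_0$ to $M^\sharp$:
\[
i^*\Delta_j(\xi^\sharp)+\Delta_i(j^*\xi^\sharp)=j_0^*\Delta_{i^\sharp}(\xi^\sharp)+\Delta_{j_0}((i^*\xi)^\sharp).
\]

The first summand on the left vanishes by Proposition \ref{prop:moving}. The second equals $\Delta_i(\xi)$ by \eqref{isolate}. By \eqref{dichotomy}, the sum $(i^*\xi)^\sharp$ is transversal near $j_0(M_0)$, so the first summand on the right vanishes by Lemma \ref{lem:easy}(2). In the last summand, the negative terms of $i^*\xi$ contribute $0$ by \eqref{dichotomy} and Lemma \ref{lem:easy}(1). The other terms contribute $0$ by Proposition \ref{prop:moving}. Hence $\Delta_i(\xi)=0$.
\end{proof}

\begin{proof}[The product formula]
By Lemma \ref{lem:basic}(4) we may assume that $\xi_1$ and $\xi_2$ are single terms, neither of them negative. Choose $e$ as in Lemma \ref{lem:movedproduct}. That lemma and the pullback formula give
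\[
\hC(j^*\xi_1^\sharp)\,\hC(j^*\xi_2^\sharp)=\hC(j^*\xi_1^\sharp\cdot j^*\xi_2^\sharp).
\]
Expand both sides using \eqref{isolate}, and cancel the products having a negative factor by Lemma \ref{lem:basic}(4).
\end{proof}

\section{Arbitrary lattices}\label{s:lattices}

Now $F=\Q$ and $\Sigma=\emptyset$, so a lattice is regular when its discriminant is squarefree. Let $L$ be any lattice of signature $(n,2)$ with $Q(L)\subset\Z$. An \emph{extension} of $L$ is such a lattice, of signature $(n',2)$, containing $L$ as a primitive sublattice.

Terms, their multisections, and the rules \eqref{formal} make sense for $L$. By linearity we need only the terms $[T,\mu]$ whose Schwartz function is the characteristic function of one coset. We suppress $v$, and always choose a representative $\mu\in(L^\vee)^d$. Terms violating \eqref{congruence} have empty multisections; we give them the class $0$ and omit them.

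For a term $\eta$ on an extension, write $\eta|_L$ for its pullback. Say that $\eta$ \emph{presents} $\xi$ if $\eta|_L$ is $\xi$ plus negative terms.

\subsection{Regular extensions}\label{ss:lattices}

Suppose $L'=L\oplus B$ is an extension, where from now on $\oplus$ is a direct sum of groups and need not be orthogonal. The \emph{extension by zero} of $\xi=[T,\mu]$ is
\[
\xi'=[T+T(\mu')-T(\mu),\mu'],
\]
where $\mu'\in(L'^\vee)^d$ pairs with $L$ as $\mu$ does, and is orthogonal to $B$.

\begin{lemma}\label{lem:lattice}
Let $L_k=L\oplus B_k$, for $1\le k\le m$, be extensions of $L$. Fix finitely many terms on $L$ and on each $L_k$. There are regular extensions
\[
L'=L\oplus B\quad\text{of }L,\qquad L_k'=L_k\oplus B\oplus B_k'\quad\text{of }L_k,
\]
such that $L'\subset L_k'$ is isometric, $[B,B_k]=0$, and each given term is presented by its extension by zero.
\end{lemma}

\begin{proof}
Given $u\in L^\vee$ and a large integer $N$, form the extension $L\oplus\Z f$ with $Q(f)=N$ and $[f,x]=[u,x]$ for $x\in L$. The vector $f-u$ spans the orthogonal complement of $L$. The extension by zero of $\mu$ is $\mu+e$, where
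\[
e_l=-\frac{[\mu_l,u]}{[f-u,f-u]}\,(f-u).
\]
The terms of $\xi'|_L$ are indexed by $y\in e+\Z^d(f-u)$, and $y=e$ gives $\xi$. As $N\to\infty$ we have $Q(e_l)\to0$ and $Q(f-u)\to\infty$. So $\xi'$ presents $\xi$ for large $N$. Negative terms restrict to negative terms, so this property survives iteration.

We claim that iterating this step, with arbitrarily large $N$ each time, leads to a regular lattice. Let $D=[L^\vee:L]$, and let $k_p$ be the dimension of the radical of the bilinear form on $L/pL$. By the Chinese remainder theorem, choose $u$ to pair nontrivially with this radical for every $p\mid D$. Whatever $N$ is, the step then lowers $k_p$ by one for $p\mid D$, and leaves $k_p\le1$ for all other $p$.

After finitely many steps, therefore, all $k_p\le1$. From then on each new discriminant
\[
2DN-D[u,u]
\]
is prime to the previous one, $D$. If $D$ is odd then the rank is even, so the next discriminant is even. If $D$ is even, then $D[u,u]$ is prime to $2D$. Dirichlet's theorem then provides arbitrarily large $N$ for which the next discriminant is prime. This proves the claim.

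Carry out these steps on $L$ and on all the $L_k$ at once. Extend each functional $u$ by zero on $B_k$, and use a common large $N$. This produces $L'$ and the lattices $L_k\oplus B$. Then apply the claim to each $L_k\oplus B$ to obtain $L_k'$.
\end{proof}

For regular $L'$ let $\MM(L')$ be the integral model of \S\ref{s:ortho}. For general $L$, choose a regular extension $L'$ and define $\MM(L)$ as the normalization of $\MM(L')$ in the Shimura variety of $L$. Given two choices $L_1$ and $L_2$, Lemma \ref{lem:lattice} provides finite morphisms
\[
\MM(L_1)\to\MM(L_1')\leftarrow\MM(L')\to\MM(L_2')\leftarrow\MM(L_2).
\]
So $\MM(L)$ is independent of the choice, and every extension induces a finite morphism of models. Away from the primes at which $L$ is not maximal, the model of \cite{HMP} is normal, flat and finite over $\MM(L')$. It therefore agrees with $\MM(L)$ there.

\begin{lemma}\label{lem:miss}
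Let $\eta=[T',\mu']$ be a term on a regular extension $L'$ of $L$. If all terms of $\eta|_L$ are negative, then $|\eta|$ does not meet the image of $\MM(L)$.
\end{lemma}

\begin{proof}
Let $W$ be the orthogonal complement of $L\otimes\Q$, and let $w$ be a basis of $L'^\vee\cap W$. The image of $\ZZ(T(w),w)$ is closed and contains the image of $\MM(L)(\C)$. By flatness it contains the image of $\MM(L)$.

A geometric point of this image lying on $|\eta|$ therefore carries tuples $\tilde w$ and $x$ of special quasi-endomorphisms, with moment matrices $T(w)$ and $T'$. By \eqref{congruence},
\[
[\tilde w_k,x_l]\equiv[w_k,\mu'_l]\pmod\Z.
\]
Define $y\in W^d$ by $[w_k,y_l]=[\tilde w_k,x_l]$. The dual of $L'^\vee\cap W$ is the projection of $L'$ to $W$. So $y$ lies in the projection of $\mu'+L'^d$, and indexes a term of $\eta|_L$. The matrix $T'-T(y)$ of this term is the moment matrix of the part of $x$ orthogonal to $\tilde w$. It is positive semi-definite, a contradiction.
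\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Let $\eta$ be a special sum on a regular extension of $L$, and let $j$ be the morphism of models. Let $\eta^-$ be the sum of the negative terms of $\eta|_L$, and put
\[
\rho(\eta)=j^*\hC(\eta)-\am\big(\gr(\bs(\eta^-))\big)\in\CH^d(\MM(L)).
\]
By Theorem \ref{thm:main}, $\rho(\eta)$ is unchanged if $\eta$ is first restricted to an intermediate regular extension. By Lemmas \ref{lem:miss} and \ref{lem:basic}(2), it vanishes if all terms of $\eta|_L$ are negative.

Now let $\eta=[T_1,\mu_1]$ be a term on a regular extension $L_1=L\oplus B_1$. The terms of $\eta|_L$ are
\[
\xi_b=[T_1-T(\mu_1+b)+T(\mu_b),\ \mu_b],\qquad b\in B_1^d,
\]
where $\mu_b$ is the orthogonal projection of $\mu_1+b$ to $L\otimes\Q$. Let $I$ be the finite set of $b$ for which $\xi_b$ is not negative. Apply Lemma \ref{lem:lattice} to $\eta$ and to the $\xi_b$ with $b\in I$.

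Since $[B,B_1]=0$, the tuple $\mu_1'+b$ is orthogonal to $B$. Also
\[
T(\mu_1'+b)-T(\mu_1')=T(\mu_1+b)-T(\mu_1).
\]
Together these show that the term of $\eta'|_{L'}$ indexed by $b$ is $\xi_b'$. As $\eta'$ presents $\eta$, the sum $\eta'|_L$ has exactly $\#I$ terms that are not negative, and the $\xi'_b$ with $b\in I$ account for all of them. Every other term of $\eta'|_{L'}$ therefore restricts to negative terms on $L$. Hence
\begin{equation}\label{compare}
\rho(\eta)=\rho(\eta')=\sum_{b\in I}\rho(\xi_b').
\end{equation}

We can now define the classes. If a term $\xi=[T,\mu]$ on $L$ is negative, put $\hC(\xi)=\am(\gr(\bs(\xi)))$. Otherwise put $\hC(\xi)=\rho(\eta)$, where $\eta$ is a term on a regular extension that presents $\xi$. Such an $\eta$ exists by Lemma \ref{lem:lattice}.

To see that the choice does not matter, let $\eta_1$ and $\eta_2$ both present $\xi$. Choose their representatives to project to $\mu$, so that $I=\{0\}$ for both, and apply Lemma \ref{lem:lattice} with $m=2$. Then \eqref{compare} shows that $\rho(\eta_1)=\rho(\xi')=\rho(\eta_2)$.

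With this definition, \eqref{compare} says that
\begin{equation}\label{toregular}
j^*\hC(\eta)=\hC(\eta|_L)
\end{equation}
for every special sum $\eta$ on a regular extension. The curvature of $\hC(\xi)$ is $\omega(\bs(\xi))$. So, as in \S\ref{s:ortho}, the pullback formula holds for sums of negative terms, and the product formula holds when one factor is such a sum.

Let $L$ be an extension of $L_0$, and present a term $\xi$ on $L$ by a term $\eta$ on a regular extension. Applying \eqref{toregular} to both $L$ and $L_0$ gives the pullback formula for $\eta|_L$. Subtracting the negative terms gives it for $\xi$.

For the product formula, present $\xi_1$ and $\xi_2$ on a common regular extension. Theorem \ref{thm:main} and \eqref{toregular} give the formula for the restrictions of the two presenting terms. Again we subtract the negative terms.

If $\Sigma$ contains the primes with $p^2\mid[L^\vee:L]$, then Theorem \ref{thm:main} over $\Z[\Sigma^{-1}]$ identifies $\rho(\eta)$ with the class of Definition \ref{def:classes}. This proves property (2) and the last assertion of the theorem.

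It remains to prove uniqueness. On a regular lattice, \eqref{isolate} and property (3) express every class in terms of classes prescribed by (1) and (2). Presentations then do the same for every lattice.\qed

\end{document}
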